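\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thmintro}{Theorem}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\cusp}{\mathrm{cusp}}
\newcommand{\res}{\mathrm{res}}
\newcommand{\low}{\mathrm{low}}
\newcommand{\enuma}[1]{\begin{enumerate}[\textup{(}a\textup{)}] {#1} \end{enumerate}}

\begin{document}

\title[Standard modules and residual cohomology]
{Standard modules and the Galois action\\ on residual cohomology of arithmetic groups}
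\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be any connected reductive group over a number field. We prove that every
cohomological representation in the residual spectrum of $G$ contributes to the
cohomology of the congruence subgroups of $G$. Its classes of lowest degree restrict
nontrivially to the boundary, and its classes of highest degree vanish. We deduce that
$\Aut (\C)$ stabilizes the set of finite parts of residual cohomological representations,
and we obtain new cases of the rationality of cuspidal cohomology.

The main tool is an archimedean version of a wall-crossing argument of Solleveld. It
shows that certain representations induced from non-tempered unitary representations are
quotients of standard modules.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $G$ be a connected reductive group over $\Q$. (Groups over number fields are included,
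by restriction of scalars.) An irreducible algebraic representation $E$ of $G(\C)$ defines
a local system on the adelic locally symmetric space $S$ of $G$. The square-integrable
harmonic forms on $S$ with values in $E$ make up a space
\[
H^*_{(2)}(E) = H^*_\cusp (E) \oplus H^*_\res (E) ,
\]
whose summands are the relative Lie algebra cohomology of the cuspidal and of the residual
spectrum of $G$ \cite{BoGa}. Passing to de Rham classes gives a map
\[
j : H^*_{(2)}(E) \to H^* (S,E) .
\]
Borel \cite{Bor} proved that $j$ embeds $H^*_\cusp (E)$ in the inner cohomology
$H^*_! (S,E)$, the image of the cohomology with compact supports. On the residual part $j$
is not injective, already for $SL_2$. This paper answers two questions about that part.

The first is whether every residual representation with nonzero cohomology has nonzero
image under $j$. Rohlfs and Speh \cite{RoSp} proved this when the archimedean component is
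the Langlands quotient attached to a cuspidal datum that is tempered at infinity. Grobner
\cite{Gro} proved injectivity below an explicit degree. In the opposite direction, Mundy
\cite{Mun} recently showed that certain residual classes above the middle degree, attached
to maximal parabolic subgroups, vanish. The general case has remained open. A cuspidal
support need not be tempered at infinity, and the exponents of a residual representation
need not lie in the negative Weyl chamber, so the Langlands classification does not apply
directly.

The second question concerns $\Aut (\C)$. Every $\gamma \in \Aut (\C)$ induces a
$\gamma$-linear, $G(\A_f)$-equivariant bijection
\[
t_\gamma : H^* (S,E) \to H^* (S, \gamma E) .
\]
Nair's work on weighted cohomology \cite{Nai} implies that, if $\pi_f$ occurs in
$H^*_{(2)}(E)$, then $\gamma \pi_f$ occurs in $H^*_{(2)}(\gamma E)$. Does $\gamma$ respect
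the difference between residual and cuspidal representations? For $GL_n$ it does
\cite{Clo,Fra}, because Hecke eigenvalues distinguish the two. For other groups Hecke
eigenvalues do not suffice. For instance, whether a Saito--Kurokawa representation is
residual or cuspidal can depend on the vanishing of a central L-value \cite{Pia}. The
question is thus related to the Galois invariance of central zeros, which was studied for
self-dual representations in \cite{CKT}. See also \cite[\S 2.2]{MoTi} for a related
rationality problem.

\subsection{Main results} \

Put $d = \dim S$. For an irreducible representation $\pi = \pi_\infty \otimes \pi_f$ in the
discrete spectrum, let $H^* (\pi)$ be its contribution to $H^*_{(2)}(E)$. If that is
nonzero, we write $r(\pi_\infty)$ for its lowest degree. Its highest degree is then
$d - r(\pi_\infty)$.

\begin{thmintro}\label{thm:A} \textup{(see Theorem \ref{thm:4.4})} \\
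Let $\pi$ be an irreducible residual representation with $H^* (\pi) \neq 0$, and put
$r = r(\pi_\infty)$.
\enuma{
\item $j$ embeds $H^r (\pi)$ in $H^r (S,E) / H^r_! (S,E)$.
\item $j$ vanishes on $H^{d-r}(\pi)$.
}
\end{thmintro}

There are no conditions on $G$, on $E$ or on the cuspidal support of $\pi$. In particular,
a cohomological representation $\pi$ in the discrete spectrum is cuspidal if and only if
$j(H^* (\pi))$ consists of inner classes.

For an irreducible $G(\A_f)$-representation $\pi_f$, let $r(\pi_f,E)$ be the lowest degree
in which $\pi_f$ occurs in $H^*_\res (E)$. If it does not occur, we put
$r(\pi_f,E) = \infty$.

\begin{thmintro}\label{thm:B} \textup{(see Theorems \ref{thm:5.2} and \ref{thm:5.3})} \\
Let $\gamma \in \Aut (\C)$.
\enuma{
\item $r(\gamma \pi_f, \gamma E) = r(\pi_f,E)$. In particular $\Aut (\C)$ stabilizes the set
of finite parts of residual cohomological representations of $G$.
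\item Suppose that $k \leq r(\pi_f,E)$ or $k \geq d - r(\pi_f,E)$. Then $t_\gamma$ maps the
$\pi_f$-isotypic part of $j (H^k_\cusp (E))$ onto the $\gamma \pi_f$-isotypic part of
$j(H^k_\cusp (\gamma E))$.
}
\end{thmintro}

Part (a) settles the second question for residual representations. For cuspidal
representations our answer is not complete: part (b) leaves open the intermediate degrees
when $\pi_f$ is the finite part of both a cuspidal and a residual representation.
Combined with Arthur's classification, it does show that $\Aut (\C)$ preserves the
cuspidality of all cohomological representations of $Sp_{2n}$ and split $SO_{2n+1}$ over
totally imaginary fields (Corollary \ref{cor:5.4}). It also yields a Galois invariance of
poles of Eisenstein series (Proposition \ref{prop:5.5}).

Both theorems rest on a description of archimedean components.

\begin{thmintro}\label{thm:C} \textup{(see Theorem \ref{thm:4.3})} \\
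Let $\pi$ be an irreducible residual cohomological representation with cuspidal support
$(M,\sigma)$. Then $\pi_\infty$ is the irreducible $G(\R)$-representation with the same
Langlands data as $\sigma_\infty$.
\end{thmintro}

\subsection{Structure of the main proof} \

The method comes from Solleveld's proof \cite{Sol}, building on \cite{KSV}, that
$\Aut (\C)$ preserves the standard modules of a $p$-adic group. There one meets a module
$I_P^G (\delta)$ for which $\delta$ is not positive with respect to $P$. Solleveld shows that
it is standard nonetheless. He moves $P$ to a positive parabolic subgroup one wall at a
time, and controls the signs at the walls where the isomorphism class could change.

We use this idea for real groups, with a different reason for the signs. Let $\rho$ be a
unitary representation of a Levi subgroup $M$, twisted by a character that is positive for
$Q = MN$. If $\rho$ is not tempered, its Langlands data $\delta$ usually fail to be positive
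for any parabolic subgroup $P \subset Q$. We prove that, when the infinitesimal character is
regular and integral, all the walls that must be crossed give irreducible representations
in corank one. So $I_P^G (\delta)$ is standard, and $I_Q^G (\rho)$ has a unique irreducible
quotient (Theorem \ref{thm:3.3}).

To apply this to a residual representation $\pi$, we look at the exponent of smallest norm
along a maximal parabolic subgroup. The corresponding part of the constant term is
square-integrable on the Levi factor (Lemma \ref{lem:4.2}). Theorem \ref{thm:C} follows by
induction on the rank.

The constituents of a standard module have no cohomology below the lowest degree of a
unitary Langlands quotient. With Theorem \ref{thm:C}, this shows that taking constant terms
is injective on $H^r (\pi)$. The use of the lowest degree of a Langlands quotient goes back
to \cite{RoSp}. We obtain Theorem \ref{thm:A}.a, and part (b) is its Poincar\'e dual.

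Theorem \ref{thm:A} characterizes the residual finite parts by a topological condition.
By \cite{GHM,Nai} that condition is stable under $\Aut (\C)$, which gives Theorem
\ref{thm:B}.

\section{Notations}

$\A = \R \times \A_f$: adeles of $\Q$

$G$: connected reductive $\Q$-group (in Section \ref{sec:3}, a real group)

$P = MN$: parabolic subgroup with Levi factor $M$ and unipotent radical $N$

$\overline P$: parabolic subgroup opposite to $P$

$I_P^G$: normalized parabolic induction

$A_M$: identity component of the real points of the maximal $\Q$-split central torus of $M$

$\mf a_P$: Lie algebra of $A_M / A_G$

$K$: identity component of a maximal compact subgroup of $G(\R)$

$S$: tower of oriented spaces $G(\Q) \backslash G(\A) / A_G K K_f$, with $K_f$ neat

$H^* (S,E)$: direct limit over $K_f$ of their cohomology with coefficients in $E$

$V^\vee$: contragredient of a representation $V$

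$\gamma V = \C \otimes_{\C,\gamma} V$: twist of $V$ by $\gamma \in \Aut (\C)$; for $E$, as a
representation of $G(\Q)$

$V[\pi_f]$: $\pi_f$-isotypic part of a semisimple $G(\A_f)$-representation $V$

\section{Standard modules for real groups} \label{sec:3}

In this section $G$ is the group of real points of a connected reductive $\R$-group, and
representations are Harish-Chandra modules. We fix a Cartan involution $\theta$ and write
$\mf g = \mf k \oplus \mf p$ for the complexified Lie algebra. Levi subgroups are taken
$\theta$-stable. We call a weight $\Lambda$ of a Cartan subalgebra \emph{regular integral}
if it lies in the real span of the algebraic characters and
\[
\langle \Lambda, \alpha^\vee \rangle \in \Z \setminus \{0\} \quad
\text{for all roots } \alpha \text{ of } G .
\]
The infinitesimal character of an algebraic representation has this property. A regular
integral weight for $G$ is also regular integral for Levi subgroups.

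\subsection{Langlands data} \

Let $\delta$ be an irreducible essentially square-integrable representation of a Levi
subgroup $M_\delta$. Let $\mf h = \mf t \oplus \mf a$ be a $\theta$-stable Cartan subalgebra
of $M_\delta$ whose split part $\mf a$ is central in $M_\delta$. The roots of $M_\delta$ are
the imaginary roots of $(\mf g,\mf h)$. Let $\Lambda \in \mf h^*$ represent the infinitesimal
character of $\delta$. We always assume that $\Lambda$ is regular integral for $G$, and we
write $\alpha > 0$ if $\langle \Lambda, \alpha^\vee \rangle > 0$. Put
\[
\nu = (\Lambda - \theta \Lambda)/2, \qquad
r(\delta) = \tfrac12 \big( \dim \mf p - \dim \mf a -
\# \{ \alpha > 0 : \theta \alpha < 0 \} \big) .
\]
Decomposing $\mf p$ along the root spaces gives
\begin{equation}\label{eq:3.1}
r(\delta) = \# \{ \alpha > 0 \text{ noncompact imaginary} \} +
\tfrac12 \# \{ \alpha > 0 \text{ complex} : \theta \alpha > 0 \} .
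\end{equation}
A parabolic subgroup $P$ with Levi factor $M_\delta$ is \emph{positive} if
$\langle \nu, \alpha^\vee \rangle \geq 0$ for all roots $\alpha$ of $P$. In that case
$I_P^G (\delta)$ is a standard module. We need the following known facts.

\begin{thm}\label{thm:3.1}
\enuma{
\item For positive $P$, $I_P^G (\delta)$ has a unique irreducible quotient
$\mc L_G (\delta)$. It does not depend on $P$, it embeds in $I_{\overline P}^G (\delta)$,
and $\mc L_G (\delta)^\vee \cong \mc L_G (\delta^\vee)$. Every irreducible representation
with regular integral infinitesimal character arises in this way, from a pair
$(M_\delta,\delta)$ which is unique up to conjugation.
\item The Jordan--H\"older content of $I_P^G (\delta)$ is the same for all parabolic
subgroups $P$ with Levi factor $M_\delta$.
\item If $\langle \Lambda, \alpha^\vee \rangle$ and
$\langle \theta \Lambda, \alpha^\vee \rangle$ have the same sign for every root $\alpha$,
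then $I_P^G (\delta)$ is irreducible.
\item $\mc L_G (\delta)$ occurs once in $I_P^G (\delta)$, and every other constituent
$\mc L_G (\delta')$ satisfies $r(\delta') > r(\delta)$.
}
\end{thm}

Parts (a) and (b) are the Langlands classification at regular infinitesimal character, see
\cite[Chapter 6]{Vog}. Part (c) is contained in \cite[Theorem 1.1]{SpVo}. Up to an additive
constant $-r(\delta)$ is Vogan's integral length, so part (d) is
\cite[Proposition 8.6.19]{Vog}.

We write $r(\mc L_G (\delta)) = r(\delta)$, and we note that $r(Y^\vee) = r(Y)$. Suppose that
$\rho = \mc L_M (\delta)$ is a representation of a Levi subgroup $M$, with infinitesimal
character regular integral for $G$. Then we put
\[
\mc L_G (\rho) := \mc L_G (\delta) .
\]
This operation is transitive in $M$ and commutes with contragredients.

We call $\rho$ essentially unitary with exponent $\lambda$ if $e^\lambda$ is a positive
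character and $\rho \otimes e^{-\lambda}$ is unitary.

\begin{thm}\label{thm:3.2}
\textup{\cite{Sal} and \cite[Theorems 5.5 and 6.16]{VoZu}} \\
Suppose that $Y = \mc L_G (\delta)$ is essentially unitary with exponent $\lambda$.
\enuma{
\item There is a $\theta$-stable parabolic subalgebra $\mf q = \mf l \oplus \mf u$ with
$\mf h \subset \mf l$, such that a suitable representative $\Lambda$ satisfies
\[
\Lambda = \Lambda_0 + \rho_{\mf l} + \lambda .
\]
Here $\rho_{\mf l}$ is half the sum of the positive roots of $\mf l$, and $\Lambda_0$ is fixed
by $\theta$ and orthogonal to the roots of $\mf l$.
\item If $Y$ has the infinitesimal character of $E^\vee$, then the lowest and the highest
degree of $H^* (\mf g,K;Y \otimes E)$ are $r(Y)$ and $\dim \mf p - r(Y)$.
}
\end{thm}

Let us relate this to the references. By \cite{Sal}, the restriction of
$Y \otimes e^{-\lambda}$ to the identity component of $G$ is a sum of Vogan--Zuckerman modules
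$A_{\mf q}$, all conjugate under $G$. Their Langlands data are given in
\cite[Theorem 6.16]{VoZu}, which yields (a). There $\mf h$ is maximally split in $\mf l$, the
positive roots of $\mf l$ are compatible with an Iwasawa decomposition, and the roots of
$\mf u$ are positive. So the roots $\alpha > 0$ with $\theta \alpha > 0$ are the roots of
$\mf u$ together with some compact imaginary roots of $\mf l$. By \eqref{eq:3.1},
$r(Y) = \dim (\mf u \cap \mf p)$. Now (b) follows from \cite[Theorem 5.5]{VoZu}.

\subsection{Crossing walls} \

\begin{thm}\label{thm:3.3}
Let $Q = MN$ be a parabolic subgroup of $G$. Let $\rho$ be an irreducible essentially unitary
$M$-representation with exponent $\lambda$, whose infinitesimal character is regular
integral for $G$. Suppose that $\langle \lambda, \beta^\vee \rangle \geq 0$ for all roots
$\beta$ of $N$. Then $I_Q^G (\rho)$ is a quotient of a standard module, and
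$\mc L_G (\rho)$ is its unique irreducible quotient.
\end{thm}
\begin{proof}
Write $\rho = \mc L_M (\delta)$, choose a positive parabolic subgroup $P_M$ of $M$ for
$\delta$, and put $P = P_M N$. Then $I_Q^G (\rho)$ is a quotient of $I_P^G (\delta)$. It
suffices to show that $I_P^G (\delta) \cong I_{P'}^G (\delta)$ for a positive $P'$.

Theorem \ref{thm:3.2}.a for $M$ gives $\Lambda = \Lambda_0 + \rho_{\mf l} + \lambda$, with
$\mf l$ contained in the Lie algebra of $M$. We claim that for every root $\beta$ of $N$:
\begin{equation}\label{eq:3.2}
\begin{aligned}
\langle \Lambda, \beta^\vee \rangle \text{ has the same sign as } &
\langle \Lambda_0 + \lambda, \beta^\vee \rangle , \\
\langle \theta \Lambda, \beta^\vee \rangle \text{ has the same sign as } &
\langle \Lambda_0 - \lambda, \beta^\vee \rangle .
\end{aligned}
\end{equation}
The weight $\Lambda$ takes the value 1 on the simple coroots of $\mf l$, and values $\geq 1$
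on all positive coroots of $G$. Hence the simple roots of $\mf l$ are simple for $G$, and the
Weyl group $W(\mf l)$ permutes the positive roots of $G$ outside $\mf l$. So for a root
$\beta$ outside $\mf l$, the sign of $\langle w \Lambda, \beta^\vee \rangle$ does not depend
on $w \in W(\mf l)$. The average of the $w \Lambda$ is $\Lambda_0 + \lambda$, which proves the
first line of \eqref{eq:3.2} for all roots outside $\mf l$. The second line is the first line
for $\theta \beta$, because $\mf l$ is $\theta$-stable, $\theta \Lambda_0 = \Lambda_0$ and
$\theta \lambda = -\lambda$.

Now let $\beta$ be a root of $P$ with $\langle \nu, \beta^\vee \rangle < 0$. As $P_M$ is
positive, $\beta$ is a root of $N$. By \eqref{eq:3.2} and
$\langle \lambda, \beta^\vee \rangle \geq 0$, we cannot have
$\langle \Lambda, \beta^\vee \rangle < 0 < \langle \theta \Lambda, \beta^\vee \rangle$.
Since $2 \nu = \Lambda - \theta \Lambda$, we cannot have
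$\langle \Lambda, \beta^\vee \rangle > 0 > \langle \theta \Lambda, \beta^\vee \rangle$ either.
Therefore
\begin{equation}\label{eq:3.3}
\langle \Lambda, \beta^\vee \rangle \, \langle \theta \Lambda, \beta^\vee \rangle > 0
\quad \text{for all roots } \beta \text{ of } P \text{ with }
\langle \nu, \beta^\vee \rangle < 0 .
\end{equation}

Let $P'$ be the positive parabolic subgroup which has the same roots orthogonal to $\nu$ as
$P$. The roots of $P$ that are not roots of $P'$ are exactly those in \eqref{eq:3.3}. Choose
a shortest sequence $P = P_0, P_1, \ldots, P_n = P'$ of adjacent parabolic subgroups with
Levi factor $M_\delta$. For each $i$, the groups $P_i$ and $P_{i+1}$ generate a parabolic
subgroup $R_i$, whose Levi factor $M_i$ has $M_\delta$ as a maximal Levi subgroup. Every root
of $M_i$ is imaginary or is, up to sign, one of the roots in \eqref{eq:3.3}. By Theorem
\ref{thm:3.1}.c for $M_i$, the representations
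\[
I_{P_i \cap M_i}^{M_i}(\delta) \quad \text{and} \quad I_{P_{i+1} \cap M_i}^{M_i}(\delta)
\]
are irreducible. By Theorem \ref{thm:3.1}.b they are isomorphic. Applying $I_{R_i}^G$ gives
$I_{P_i}^G (\delta) \cong I_{P_{i+1}}^G (\delta)$ for all $i$.
\end{proof}

\subsection{Vanishing in low degrees} \

The next lemma extends the lower bound in Theorem \ref{thm:3.2}.b to representations that
need not be unitary. It is a consequence of standard results, and we include the argument.

\begin{lem}\label{lem:3.4}
Let $Y$ be irreducible, with the infinitesimal character of $E^\vee$. Then
$H^k (\mf g,K; Y \otimes E) = 0$ for $k < r(Y)$.
\end{lem}
\begin{proof}
Write $Y = \mc L_G (\delta)$, let $P$ be positive and put $X = I_{\overline P}^G (\delta)$.
Let $\overline N$ be the unipotent radical of $\overline P$. By
\cite[Theorem III.3.3]{BoWa}, $H^* (\mf g,K;X \otimes E)$ is the relative Lie algebra
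cohomology of $\delta$ with coefficients in a finite dimensional $M_\delta$-representation,
shifted upwards by
\[
\ell = \# \{ \text{roots } \beta \text{ of } \overline N : \beta > 0 \} .
\]
The cohomology of $\delta$ vanishes in degrees below the first term of \eqref{eq:3.1}, see
\cite[\S II.5]{BoWa}.

The involution $\beta \mapsto -\theta \beta$ permutes the roots of $\overline N$, and for
these roots
\[
\langle \Lambda, \beta^\vee \rangle + \langle \Lambda, -\theta \beta^\vee \rangle =
2 \langle \nu, \beta^\vee \rangle \leq 0 .
\]
So an orbit $\{ \beta, -\theta \beta \}$ contains at most one positive root. It contains one
precisely when $\beta$ and $\theta \beta$ have the same sign. Hence $\ell$ is the second term
of \eqref{eq:3.1}, and $H^k (\mf g,K;X \otimes E) = 0$ for $k < r(Y)$.

We conclude by descending induction on $r(Y)$, which is bounded above. By Theorem
\ref{thm:3.1}, $Y$ embeds in $X$ and every constituent $Y'$ of $X/Y$ has $r(Y') > r(Y)$.
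For $k < r(Y)$, both outer terms of the exact sequence
\[
H^{k-1}(\mf g,K; (X/Y) \otimes E) \to H^k (\mf g,K; Y \otimes E) \to
H^k (\mf g,K; X \otimes E)
\]
therefore vanish.
\end{proof}

\section{Residual representations} \label{sec:4}

From now on $G$ is defined over $\Q$. We fix a minimal parabolic $\Q$-subgroup, and
parabolic subgroups are standard. An automorphic form is \emph{essentially
square-integrable} if it is invariant under $A_G$ and square-integrable on
$A_G G(\Q) \backslash G(\A)$, after a twist by a character of $G(\Q) \backslash G(\A)$.

\subsection{Constant terms} \

For $P = MN$, let $\mc A_P$ be the space of automorphic forms on
$N(\A) M(\Q) \backslash G(\A)$. It is induced from the space of automorphic forms for $M$.
Let $\sigma$ be an irreducible cuspidal automorphic representation of $M(\A)$, not
necessarily unitary. The $\sigma$-isotypic cusp forms, multiplied by polynomials on the Lie
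algebra of $A_M$, induce a direct summand $\mc A_{P,\sigma}$ of $\mc A_P$. For
$\phi \in \mc A_G$ we denote the constant term along $P$ by $\phi_P$, and its component in
$\mc A_{P,\sigma}$ by $\phi_{P,\sigma}$.

A \emph{cuspidal support} $\mf c$ is a $G(\Q)$-conjugacy class of pairs $(M,\sigma)$. Let
$\mc A_{\mf c}$ be the space of $\phi \in \mc A_G$ with $\phi_{P,\sigma} = 0$ whenever
$(M,\sigma) \notin \mf c$. When $\phi$ is $A_G$-invariant, its \emph{exponents along $P$} are
the generalized weights $\chi \in \mf a_{P,\C}^*$ of $A_M$ on the normalized constant term.
For $P \subset Q$, an exponent along $P$ restricts to an exponent along $Q$.

\begin{thm}\label{thm:4.1}
\textup{\cite[I.3.7, I.4.11 and \S III.3]{MoWa}, see also \cite[\S 1]{FrSc}}
\enuma{
\item If $\phi_{P,\sigma} = 0$ for all $P$ and $\sigma$, then $\phi = 0$. Moreover
$\mc A_G = \bigoplus_{\mf c} \mc A_{\mf c}$.
\item An $A_G$-invariant automorphic form is square-integrable if and only if, for every
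maximal parabolic subgroup $Q$, the real parts of its exponents along $Q$ are negative on
the positive ray of $\mf a_Q$.
}
\end{thm}

Part (b) is usually stated with the exponents of the $\phi_{P,\sigma}$. The two versions
are equivalent, because the exponents along $Q$ are the restrictions of those exponents for
$P \subset Q$. In particular the decomposition in part (a) preserves square-integrability.

The next argument is in the spirit of the geometric lemma behind the Langlands
classification.

\begin{lem}\label{lem:4.2}
Let $\pi \subset \mc A_{\mf c}$ be irreducible, $A_G$-invariant, square-integrable and not
cuspidal. There exist a maximal parabolic subgroup $Q = MN$, an irreducible space $\rho$ of
square-integrable automorphic forms on $A_M M(\Q) \backslash M(\A)$, and an embedding
\[
\pi \hookrightarrow I_Q^G (\rho \otimes e^\chi) \qquad \chi \in \mf a_{Q,\C}^*
\]
with $\mathrm{Re}\, \chi$ negative. Moreover $\rho \otimes e^\chi$ has a single cuspidal
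support, and that is contained in $\mf c$.
\end{lem}
\begin{proof}
We identify the spaces $\mf a_P$ with their duals, via an inner product that is invariant
under the Weyl group. For a maximal parabolic subgroup $Q$, let $u_Q$ be the positive unit
vector in $\mf a_Q$. By Theorem \ref{thm:4.1}.b, every exponent $\chi$ of $\pi$ along $Q$ has
$\mathrm{Re}\, \chi = -m \, u_Q$ with $m > 0$. There are finitely many such pairs $(Q,\chi)$,
and at least one because $\pi$ is not cuspidal. Choose a pair with minimal $m$.

The $\chi$-part of the constant term along $Q$ is a nonzero equivariant map on $\pi$. We take
its coefficient of highest degree with respect to the polynomials on $\mf a_Q$. That gives
an embedding $\pi \to I_Q^G (V \otimes e^\chi)$, where $V$ is a space of automorphic forms on
$A_M M(\Q) \backslash M(\A)$. We take $V$ minimal with this property.

Consider a maximal parabolic subgroup of $M$. It is $P \cap M$, where $P = Q \cap Q'$ for a
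maximal parabolic subgroup $Q' \neq Q$. The exponents of $V$ along $P \cap M$ have the form
$\xi - \chi$, where $\xi$ is an exponent of $\pi$ along $P$ that restricts to $\chi$. Write
\[
\mathrm{Re}\, \xi = -m \, u_Q + x \beta ,
\]
with $\beta$ the simple root of $P \cap M$. The restriction of $\xi$ to $\mf a_{Q'}$ is an
exponent of $\pi$. By the minimality of $m$:
\[
-m \, (u_Q,u_{Q'}) + x \, (\beta,u_{Q'}) = (\mathrm{Re}\, \xi, u_{Q'}) \leq -m .
\]
Since $(u_Q,u_{Q'}) < 1$ and $(\beta,u_{Q'}) > 0$, we get $x < 0$. By Theorem
\ref{thm:4.1}.b for $M$, the forms in $V$ are square-integrable.

Now project $V$ to one cuspidal support for $M$, and then to an irreducible summand $\rho$,
so that the map from $\pi$ stays nonzero. By the transitivity of constant terms, that
cuspidal support is contained in $\mf c$.
\end{proof}

\subsection{The archimedean component} \

\begin{thm}\label{thm:4.3}
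Let $\pi \subset \mc A_{\mf c}$ be irreducible and essentially square-integrable, with regular
integral infinitesimal character. Then $\pi_\infty \cong \mc L_{G(\R)}(\sigma_\infty)$ for
every pair $(M_0,\sigma) \in \mf c$.
\end{thm}
\begin{proof}
The right hand side depends only on $\mf c$. We use induction on the semisimple $\Q$-rank of
$G$. For cuspidal $\pi$ there is nothing to prove. Otherwise we twist $\pi$ by a positive
character to make it $A_G$-invariant, and we take $(Q,\rho,\chi)$ from Lemma \ref{lem:4.2}.

The representation $\rho_\infty \otimes e^\chi$ induces the infinitesimal character of
$\pi_\infty$, so its own infinitesimal character is regular integral for $G$. In particular
$\chi$ is real. By the induction hypothesis
\[
\rho_\infty \otimes e^\chi \cong \mc L_{M(\R)}(\sigma_\infty)
\]
for some $(M_0,\sigma) \in \mf c$ with $M_0 \subset M$. The contragredient $\pi_\infty^\vee$
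is a quotient of $I_Q^G (\rho_\infty^\vee \otimes e^{-\chi})$. Here $\rho_\infty^\vee$ is
unitary and $-\chi$ is positive on the roots of $N$. Theorem \ref{thm:3.3} gives
$\pi_\infty^\vee \cong \mc L_{G(\R)}(\rho_\infty^\vee \otimes e^{-\chi})$. Hence
\[
\pi_\infty \cong \mc L_{G(\R)}(\rho_\infty \otimes e^\chi) \cong
\mc L_{G(\R)}(\sigma_\infty) . \qedhere
\]
\end{proof}

\subsection{The classes of lowest and highest degree} \

From here on, all spaces of automorphic forms are cut down to the part where $A_G$ acts as on
$E^\vee$ and where the generalized infinitesimal character is that of $E^\vee$. For a
subquotient $V$ of such a space we abbreviate
\[
H^* (V) = H^* (\mf g / \mathrm{Lie}(A_G)_\C , K ; V \otimes E) .
\]
As $H^* (\mf g,K;V \otimes E)$ is the tensor product of $H^* (V)$ with an exterior algebra,
the two have the same lowest degree. Let $\mc A^2_{\mf c}$ be the essentially
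square-integrable part of $\mc A_{\mf c}$. Then
\[
H^*_{(2)}(E) = \bigoplus\nolimits_{\mf c} H^* (\mc A^2_{\mf c}) .
\]
We call $\mf c$ \emph{residual} if $\mc A^2_{\mf c} \neq 0$ and the Levi subgroups in $\mf c$
are proper. The residual $\mf c$ make up $H^*_\res (E)$. By Theorem \ref{thm:4.3}, all
irreducible summands of $\mc A^2_{\mf c}$ have the same archimedean component $Y_{\mf c}$.
Put $r_{\mf c} = r(Y_{\mf c})$. By Theorem \ref{thm:3.2}.b, the lowest and the highest degree
of $H^* (\mc A^2_{\mf c})$ are $r_{\mf c}$ and $d - r_{\mf c}$. We define
\[
H_\low (E) = \bigoplus\nolimits_{\mf c \text{ residual}} H^{r_{\mf c}}(\mc A^2_{\mf c}) .
\]
It is a direct summand of $H^*_{(2)}(E)$ in a canonical way.

We recall how constant terms compute restriction to the boundary. Let $S_P$ be the tower of
spaces $P(\Q) \backslash G(\A) / A_G K K_f$. For $P \neq G$ the map $S_P \to S$ factors, up to
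homotopy, through the Borel--Serre boundary. Hence the pullback
$H^* (S,E) \to H^* (S_P,E)$ vanishes on $H^*_! (S,E)$. By Franke's theorem
\cite[Theorem 18]{Fra} for $G$ and for $M$, together with the theorems of van Est and Kostant
(see \cite{Sch}), there are isomorphisms
\begin{equation}\label{eq:4.1}
H^* (S,E) \cong H^* (\mc A_G) \quad \text{and} \quad H^* (S_P,E) \cong H^* (\mc A_P) .
\end{equation}
Under these, the pullback is induced by $\phi \mapsto \phi_P$.

\begin{thm}\label{thm:4.4}
\enuma{
\item Let $y \in H^*_{(2)}(E)$ with $j(y) \in H^*_! (S,E)$. Then the component of $y$ in
$H_\low (E)$ is zero.
\item For every residual $\mf c$, the map $j$ vanishes on
$H^{d - r_{\mf c}}(\mc A^2_{\mf c})$.
}
\end{thm}
\begin{proof}
(a) Fix a residual $\mf c$. Let $\mc B$ be the direct sum of the $\mc A_{P,\sigma}$ with
$P = MN$ and $(M,\sigma) \in \mf c$, and consider
\[
b : \mc A_G \to \mc B, \qquad \phi \mapsto (\phi_{P,\sigma})_{P,\sigma} .
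\]
By Theorem \ref{thm:4.1}.a, $b$ is injective on $\mc A_{\mf c}$ and zero on the other summands
of $\mc A_G$. All the $P$ that appear are proper, so by \eqref{eq:4.1} the induced map
$H^* (S,E) \to H^* (\mc B)$ annihilates $j(y)$. Thus it suffices to prove that
\begin{equation}\label{eq:4.2}
H^{r_{\mf c}}(\mc A^2_{\mf c}) \to H^{r_{\mf c}}(\mc B) \quad \text{is injective.}
\end{equation}

At the archimedean place, $\mc B$ is a union of modules of finite length. Their constituents
are constituents of the $I_P^G (\sigma_\infty)$ with $(M,\sigma) \in \mf c$. Write
$\sigma_\infty = \mc L_{M(\R)}(\delta)$. Then $I_P^G (\sigma_\infty)$ is a quotient of a
representation parabolically induced from $\delta$, and $Y_{\mf c} = \mc L_{G(\R)}(\delta)$ by
Theorem \ref{thm:4.3}. By parts (b) and (d) of Theorem \ref{thm:3.1}, every constituent $Y$
of $\mc B$ has $r(Y) \geq r_{\mf c}$. Cohomology commutes with direct limits, so Lemma
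\ref{lem:3.4} gives
\[
H^{r_{\mf c} - 1} \big( \mc B / b (\mc A^2_{\mf c}) \big) = 0 .
\]
The long exact cohomology sequence now yields \eqref{eq:4.2}.

(b) Regard $z \in H^{d - r_{\mf c}}(\mc A^2_{\mf c})$ as a square-integrable harmonic form, at
some finite level. By Poincar\'e duality we must show that $\int z \wedge u = 0$ for every
closed, compactly supported, $E^\vee$-valued form $u$ of degree $r_{\mf c}$.

Let $h \in H^{r_{\mf c}}_{(2)}(E^\vee)$ be the harmonic projection of $u$. By the Kodaira
decomposition, $u - h$ is an $L^2$-limit of differentials of compactly supported forms. Hence
$u - h$ pairs to zero with every closed square-integrable form. This has two consequences:
$\int z \wedge u = \int z \wedge h$, and $j(h)$ is the class of $u$. The latter is inner, so by
part (a) $h$ has no component in $H_\low (E^\vee)$.

The space $\mc A^2_{\mf c}$ pairs to zero with all cusp forms, and with every irreducible
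representation whose archimedean component differs from $Y_{\mf c}^\vee$. Since
$r(Y_{\mf c}^\vee) = r_{\mf c}$, the integral $\int z \wedge h$ depends only on the component
of $h$ in $H_\low (E^\vee)$. Therefore it vanishes.
\end{proof}

\section{The action of the Galois group on cohomology} \label{sec:5}

Singular cohomology, with or without compact supports, commutes with change of the
coefficient field. That defines $t_\gamma$ on $H^* (S,E)$, and shows that it maps
$H^*_! (S,E)$ onto $H^*_! (S,\gamma E)$. We need the analogue for harmonic forms, which is also
the starting point of \cite{CKT}.

\begin{thm}\label{thm:5.1} \textup{\cite{GHM,Nai}} \\
For $\gamma \in \Aut (\C)$ there is a $\gamma$-linear, $G(\A_f)$-equivariant, graded bijection
$t_\gamma : H^*_{(2)}(E) \to H^*_{(2)}(\gamma E)$ with $j \circ t_\gamma = t_\gamma \circ j$.
\end{thm}
\begin{proof}
We recall how this follows from the references. The two middle weighted cohomology groups of
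\cite{GHM} fit in a sequence
\[
H^*_c (S,E) \to W^+ (E) \to W^- (E) \to H^* (S,E) .
\]
They are defined by truncating a complex of sheaves according to the weights of $\Q$-split
tori. Hence $t_\gamma$ is defined on all four terms, compatibly with the maps. By
\cite[Theorem A]{Nai}, $W^+ (E)$ and $W^- (E)$ are computed by Franke's complexes of forms which,
with all derivatives, are square-integrable after multiplication by every power (respectively
some negative power) of the logarithmic height. Integration gives a perfect pairing between
$W^- (E)$ and $W^+ (E^\vee)$ at each finite level.

Square-integrable harmonic forms lie in the smaller complex, by Theorem \ref{thm:4.1}.b. A
closed form in that complex differs from its harmonic projection by a form that pairs to zero
with $W^+ (E^\vee)$, as in the proof of Theorem \ref{thm:4.4}.b. A nonzero harmonic form pairs
nontrivially with its conjugate Hodge dual. Hence $H^*_{(2)}(E)$ is identified with the image
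of $W^+ (E) \to W^- (E)$, on which $t_\gamma$ is defined.
\end{proof}

\subsection{The Galois action on residual representations} \

\begin{thm}\label{thm:5.2}
Let $\pi_f$ be an irreducible $G(\A_f)$-representation and let $\gamma \in \Aut (\C)$. Then
$r(\gamma \pi_f,\gamma E) = r(\pi_f,E)$. If this number $r$ is finite, then the multiplicity
of $\pi_f$ in $H^r_\res (E)$ equals that of $\gamma \pi_f$ in $H^r_\res (\gamma E)$.
\end{thm}
\begin{proof}
Consider the graded semisimple $G(\A_f)$-representation
\[
B^* (E) = H^*_{(2)}(E) \big/ j^{-1} \big( H^*_! (S,E) \big) .
\]
By Theorem \ref{thm:5.1}, $\gamma B^* (E) \cong B^* (\gamma E)$. Cuspidal classes are inner, so
$B^* (E)$ is a quotient of $H^*_\res (E)$. Hence $B^k (E)[\pi_f] = 0$ for $k < r(\pi_f,E)$.

Suppose that $r = r(\pi_f,E)$ is finite. Every residual $\mf c$ for which $\pi_f$ occurs in
$\mc A^2_{\mf c}$ has $r_{\mf c} \geq r$. Thus $H^r_\res (E)[\pi_f] \subset H_\low (E)$, and
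Theorem \ref{thm:4.4}.a shows that
\begin{equation}\label{eq:5.1}
H^r_\res (E)[\pi_f] \to B^r (E)[\pi_f] \quad \text{is an isomorphism.}
\end{equation}
So both $r(\pi_f,E)$ and the multiplicity in that degree are determined by $B^* (E)$.
\end{proof}

\subsection{The Galois action on cuspidal representations} \

The harmonic projection of a closed compactly supported form has the same class in
$H^* (S,E)$ as the form itself. Hence $H^*_! (S,E)$ lies in the image of $j$, and in
particular it is semisimple.

\begin{thm}\label{thm:5.3}
Put $r = r(\pi_f,E)$ and suppose that $k \leq r$ or $k \geq d - r$. Then
\[
j \big( H^k_\cusp (E)[\pi_f] \big) = H^k_! (S,E)[\pi_f] ,
\]
and $t_\gamma$ maps this space onto $j \big( H^k_\cusp (\gamma E)[\gamma \pi_f] \big)$.
\end{thm}
\begin{proof}
An element of $H^k_! (S,E)[\pi_f]$ can be written as $j(x) + j(y)$, with
$x \in H^k_\cusp (E)[\pi_f]$ and $y \in H^k_\res (E)[\pi_f]$. Then $j(y)$ is inner. If $k < r$
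or $k > d - r$, then $y = 0$ for degree reasons. If $k = r$, then $y = 0$ by \eqref{eq:5.1}.
If $k = d - r$, then $y$ is a sum of classes of highest degree, and $j(y) = 0$ by Theorem
\ref{thm:4.4}.b. This proves the equality.

By Theorem \ref{thm:5.2}, the same equality holds for $(\gamma \pi_f,\gamma E)$ in degree $k$.
Finally, $t_\gamma$ preserves inner cohomology.
\end{proof}

\begin{cor}\label{cor:5.4}
Let $\pi$ be an irreducible cuspidal representation with $H^* (\pi) \neq 0$. In each of the
following cases, $\gamma \pi_f$ is the finite part of a cuspidal cohomological representation
for all $\gamma \in \Aut (\C)$.
\enuma{
\item $r(\pi_\infty) \leq r(\pi_f,E)$.
\item $G$ is the restriction of scalars of $Sp_{2n}$ or of split $SO_{2n+1}$ from a totally
imaginary number field.
}
\end{cor}
\begin{proof}
(a) Apply Theorem \ref{thm:5.3} with $k = r(\pi_\infty)$.

(b) By part (a), it suffices to show that every representation in the discrete spectrum with
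finite part $\pi_f$ has archimedean component $\pi_\infty$. By \cite[Theorem 1.5.2]{Art}, all
these representations lie in the packet of one global parameter $\psi$, which is determined
by $\pi_f$. We show that its packet at an archimedean place $v$ contains only $\pi_v$.

The parameter $\psi_v$ is a sum of representations $z^a \bar z^b \boxtimes \mathrm{Sym}^m$ of
$\C^\times \times SL_2 (\C)$, with $|\mathrm{Re}(a+b)| < 1$. It has the infinitesimal character
of $\pi_v$. Integrality gives $a + b \in \Z$, so $a + b = 0$. Regularity implies that at most
one summand is self-dual. For such a parameter, the packet consists of the constituents of a
representation induced from a unitary character of a Levi subgroup \cite{MoRe}. That
representation is unitary, and it has a unique irreducible quotient by Theorem \ref{thm:3.3}
with $\lambda = 0$. Hence it is irreducible.
\end{proof}

\subsection{Poles of Eisenstein series} \

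Let $\delta_P$ be the modular character of $P(\A_f)$. Following \cite{KSV,Sol}, we define a
quadratic character $\epsilon_{P,\gamma}$ of $M(\A_f)$ by
$\gamma \delta_P^{1/2} = \delta_P^{1/2} \epsilon_{P,\gamma}$. It is the same for all parabolic
subgroups with Levi factor $M$ \cite[Lemma 5.11]{KSV}.

\begin{prop}\label{prop:5.5}
Let $(M,\sigma)$ represent a residual cuspidal support for $(G,E)$. Assume that $\sigma_f$ is
not the finite part of a residual representation of $M$. For every $\gamma \in \Aut (\C)$
there is a cuspidal representation $\sigma'$ of $M(\A)$ such that
\begin{itemize}
\item $\sigma'_f \cong \gamma \sigma_f \otimes \epsilon_{P,\gamma}$, and $A_M$ acts on $\sigma$
and $\sigma'$ by the same character,
\item $(M,\sigma')$ represents a residual cuspidal support for $(G,\gamma E)$.
\end{itemize}
\end{prop}
\begin{proof}
Let $\mf c$ be the class of $(M,\sigma)$ and take a nonzero
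$y \in H^{r_{\mf c}}(\mc A^2_{\mf c})$. The statement is invariant under conjugation of
$(M,\sigma)$. So by \eqref{eq:4.2} we may assume that the pullback $y_P \in H^* (S_P,E)$ of
$j(y)$ has a nonzero component in $H^* (\mc A_{P,\sigma})$.

Let $S^M$ be the tower of locally symmetric spaces of $M$. The representation $H^* (S_P,E)$
is obtained by unnormalized induction from
\[
\bigoplus\nolimits_i \Big( H^{*-i} \big( S^M, H^i (\mathrm{Lie}(N),E) \big) \otimes
\C [\pi_0 G(\R)] \Big)^{\pi_0 M(\R)} ,
\]
see \cite{Sch}. This description is compatible with $t_\gamma$. The constant terms of
$\mc A_{\mf c}$ along $P$ are cuspidal, so $y_P$ is induced from cuspidal classes on $S^M$.
Its component for $\sigma_f \otimes \delta_P^{1/2}$ is nonzero.

By the assumption on $\sigma_f$, Theorem \ref{thm:5.3} for $M$ applies to
$\sigma_f \otimes \delta_P^{1/2}$ in all degrees. Hence $t_\gamma (y_P)$ has a nonzero component
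in $H^* (\mc A_{P,\sigma'})$, for some cuspidal $\sigma'$ with
\[
\sigma'_f \otimes \delta_P^{1/2} \cong \gamma (\sigma_f \otimes \delta_P^{1/2}) .
\]
The characters of $A_M$ on $\sigma$ and $\sigma'$ are determined by the weights of a
$\Q$-split torus on the respective coefficient systems, and $\gamma$ does not change those.

By Theorem \ref{thm:5.1}, $t_\gamma (y_P)$ is the pullback of $j (t_\gamma y)$. Only forms with
cuspidal support $(M,\sigma')$ have nonzero image in $\mc A_{P,\sigma'}$. Thus
$t_\gamma y \in H^*_{(2)}(\gamma E)$ has a nonzero component with that cuspidal support.
\end{proof}

Suppose that $P$ is maximal and that the exponent of $\sigma$ is positive. Then $(M,\sigma)$ is
residual precisely when some Eisenstein series attached to $\sigma$ has a pole at that exponent
\cite[\S IV.3 and \S V.3]{MoWa}. So Proposition \ref{prop:5.5} says that such a pole for
$\sigma$ forces a pole at the same point for $\sigma'$. This requires neither genericity nor
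temperedness of $\sigma$.

\end{document}
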